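# Optimal uniform bounds for the representation growth of p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larsen and Lubotzky proved that compact open subgroups of isotropic simple groups over non-archimedean local fields have representation growth of degree at least 1/15. We prove that the best possible constant is 2/9. In characteristic zero we also lower the known universal upper bound from 2 to the best possible value, 1.

## 1. Results

Let $R_n(\Gamma)$ be the number of irreducible complex representations of $\Gamma$ of dimension at most $n$, continuous if $\Gamma$ is profinite. Put
$$\rho(\Gamma)=\limsup_{n\to\infty}\frac{\log R_n(\Gamma)}{\log n}.$$
This is a commensurability invariant [LL, Cor. 4.5]. Throughout, $K$ is a non-archimedean local field, $G$ is a nontrivial connected semisimple $K$-group, and $U\subset G(K)$ is a compact open subgroup.

**Previous results.** Larsen and Lubotzky [LL] proved the following.

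- If $G$ is almost simple with Coxeter number $h$, then $\rho(U)\ge 2/h$ (Prop. 6.6).
- If $G$ is moreover isotropic, then $\rho(U)\ge1/15$ (Thm. 8.1). For $\mathrm{SL}_n$, their proof gives a bound tending to $2/11$.
- Every finitely generated group with an infinite linear image has $\rho\ge1/15$ (Thm. 9.1).

They suggested that $1/15$ is not optimal. I know of no later improvement of it.

In characteristic zero, Aizenbud and Avni [AA] gave the first upper bounds independent of the rank. The best previous general bound is $\rho(U)<2$, due to Budur [B] for $\mathrm{SL}_n$ and to Herbig, Schwarz and Seaton [HSS] for all $G$. Exact values are known for anisotropic groups [LL]. Under restrictions on the residue characteristic, they are also known for $\mathrm{SL}_2$, $\mathrm{SL}_3$ and $\mathrm{SL}_4$ [J, AKOV, Z].

**New results.**

**Theorem A.** *Let $K$ have any characteristic. If $G$ is almost $K$-simple and isotropic, then $\rho(U)>2/9$. For $G=\mathrm{SL}_n$ we have $\rho(U)\ge1/4$.*

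**Theorem B.** *Let $\operatorname{char}K=0$ and $G=\mathrm{SL}_3(D)$, where $D$ is a central division $K$-algebra of prime degree $d\ge5$. Then*
$$\rho(U)\le \frac29+\frac{236}{d}.$$
*Hence the constant $2/9$ in Theorem A is best possible over every $p$-adic field.*

**Theorem C.** *Let $\operatorname{char}K=0$. Then $\rho(U)\le1$ for every $G$. If $G$ has type $A_{n-1}$ with $n\ge4$, then $\rho(U)\le1/2$.*

Since $\rho\ge2/h$, the two bounds in Theorem C are attained by $\mathrm{SL}_2$ and $\mathrm{SL}_4$.

**Corollary D.** *A finitely generated group $\Gamma$ with an infinite linear image over some field satisfies $\rho(\Gamma)\ge6/25$.*

In particular, $1/4\le\rho(\mathrm{SL}_n(\mathbb Z_p))\le1/2$ for all $n\ge4$. We do not determine the exact value, and we do not claim that $6/25$ is optimal.

## 2. Lower bounds

Let $\mathfrak o$, $\pi$ and $q$ be the valuation ring, a uniformizer and the residue cardinality of $K$. For now, let $G$ be simply connected and absolutely almost simple, with Lie algebra $\mathfrak g$ and maximal split torus $S$.

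**Proposition 2.1.** *Let $\lambda\in X_*(S)\otimes\mathbb Q$, and let $a$ run over its weights on $\mathfrak g$, with multiplicity. If all $|a|\le2$, then*
$$\rho(U)\ \ge\ r(\lambda):=\frac{\sum_{a>0}\min(a,2-a)}{\sum_a\max(1,a)}.$$

We shall induce characters whose intertwining sets are compact, an idea familiar from the construction of supercuspidal representations.

**Lemma 2.2.** *There is $f\in\mathfrak g^*$ that is nonzero on the Lie algebra $\mathfrak u_P$ of the unipotent radical of every proper parabolic $K$-subgroup $P$.*

*Proof.* The group $G$ contains an anisotropic maximal $K$-torus $T$ [KP, §10.5]. Since $G$ is simply connected, the vectors $H_\alpha=[E_\alpha,E_{-\alpha}]$ attached to the absolute roots of $T$ are nonzero in every characteristic. Choose a $K$-rational $f$ that kills all root spaces and no $H_\alpha$.

Over $\overline K$, the Bruhat decomposition gives $P=nP'n^{-1}$ with $P'\supset T$ and $n=\prod u_\alpha(x_\alpha)$. The product runs over the positive roots $\alpha$ with $E_{-\alpha}\in\mathfrak u_{P'}$. We have $n\ne1$, because a proper parabolic $K$-subgroup cannot contain $T$. Choose $\alpha$ of least height with $x_\alpha\neq0$. Then
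$$f(\operatorname{Ad}(n)E_{-\alpha})=\pm x_\alpha f(H_\alpha)\ne0.\qquad\square$$

*Proof of Proposition 2.1.* By scaling $\lambda$ and passing to a limit, we may assume that all $|a|<2$.

**Volumes.** Embed $G$ in $\mathrm{GL}_m$ with $S$ diagonal. Put
$$\mathfrak g_0=\mathfrak g\cap M_m(\mathfrak o),\qquad G_j=G(K)\cap(1+\pi^jM_m(\mathfrak o)).$$
Choose an $S$-equivariant linear projection $\operatorname{pr}:M_m(K)\to\mathfrak g$. The map $g\mapsto\operatorname{pr}(g-1)$ has a local analytic inverse $e(Y)=1+Y+O(\|Y\|^2)$, whose power series is $S$-equivariant by uniqueness.

Fix a large $j_0$. For $j\ge j_0$, the map $e$ is a bijection $\pi^j\mathfrak g_0\to G_j$ that distorts Haar measure boundedly. For $z\in S(K)$, we have $ze(Y)z^{-1}=e(\operatorname{Ad}(z)Y)$ whenever $Y$ and $\operatorname{Ad}(z)Y$ lie in $\pi^{j_0}\mathfrak g_0$.

Let $k$ be large, with $k\lambda$ integral. Set $s=(k\lambda)(\pi)$ and $U_k=sG_{j_0}s^{-1}$. The preceding remarks give, uniformly in $k$ and $j\ge j_0$,
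$$\operatorname{vol}(G_j\cap U_k)\asymp q^{-\sum_a\max(j,ka)}.\tag{2.1}$$

**Intertwining.** Take $f$ from Lemma 2.2, scaled so that $f(\operatorname{pr}M_m(\mathfrak o))\subset\mathfrak o$. Let $\psi$ be a character of $K$ that is trivial on $\mathfrak o$ but not on $\pi^{-1}\mathfrak o$. Then
$$\theta(g)=\psi\big(\pi^{-2k}f(\operatorname{pr}(g-1))\big)$$
is a character of the abelian group $G_k/G_{2k}$.

We claim that there are a constant $c$ and a compact set $C\subset G(K)$ such that, for all large $k$,
$$\theta(g)=\theta(ugu^{-1})\ \text{ for all } g\in G_{2k-c}\cap u^{-1}G_{2k-c}u\quad\Longrightarrow\quad u\in C.\tag{2.2}$$

By the Cartan decomposition, write $u=yzx^{-1}$. Here $x,y$ lie in a fixed compact set, and $z\in S(K)$ satisfies $|\beta(z)|\le1$ for all simple relative roots $\beta$. Let $\mathfrak u_\beta=\mathfrak u_P$ for the standard maximal parabolic $P$ attached to $\beta$. By compactness and Lemma 2.2, there is a constant $c_1$ such that

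- conjugation by $x$ or $y$ multiplies norms by at most $|\pi|^{-c_1}$;
- $f(\operatorname{Ad}(x)(\mathfrak u_\beta\cap\mathfrak g_0))\supset\pi^{c_1}\mathfrak o$.

Put $c=2c_1+1$. For large $k$, we can choose $Y\in\pi^{2k-c_1-1}(\mathfrak u_\beta\cap\mathfrak g_0)$ so that $g=xe(Y)x^{-1}\in G_{2k-c}$ has $\theta(g)\ne1$. If $|\beta(z)|\le|\pi|^c$, then $ugu^{-1}\in G_{2k}$, contrary to the hypothesis of (2.2). So all $|\beta(z)|$ lie between $|\pi|^c$ and $1$, which proves the claim.

**Counting.** Put $H_k=G_k\cap U_k$. Since all $a<2$, this group contains $G_{2k-c}$ for large $k$. The character $\theta|_{G_{2k-c}}$ has $[H_k:G_{2k-c}]$ extensions $\chi$ to $H_k$.

Suppose that $\operatorname{Ind}_{H_k}^{U_k}\chi$ and $\operatorname{Ind}_{H_k}^{U_k}\chi'$ share a constituent. By Mackey's formula, some $u\in U_k$ satisfies $\chi'(g)=\chi(ugu^{-1})$ on
$$H_k\cap u^{-1}H_ku=H_k\cap u^{-1}G_ku.$$
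By (2.2), $u\in C$. Thus the displayed subgroup has bounded index in $H_k$, and there are $O([U_k\cap G_{j_0}:H_k])$ possibilities for the coset $H_ku$. For fixed $\chi$, there are therefore only $O([U_k\cap G_{j_0}:H_k])$ possible $\chi'$.

By (2.1), we can select
$$\gg\frac{[H_k:G_{2k-c}]}{[U_k\cap G_{j_0}:H_k]}\asymp q^{k\sum_a(2-2\max(1,a)+\max(0,a))}=q^{k\sum_{a>0}\min(a,2-a)}$$
pairwise disjoint induced representations. Each has dimension $[U_k:H_k]\asymp q^{k\sum_a\max(1,a)}$. Since $U_k\cong G_{j_0}$, the proposition follows. $\square$

### Proof of Theorem A

Let $\widetilde G$ be the simply connected cover of $G$. The map $\widetilde G(K)\to G(K)$ is proper with finite kernel, and its image is normal with abelian quotient. So either $U$ has an infinite abelian quotient and $\rho(U)=\infty$, or $U$ is commensurable with a compact open subgroup of $\widetilde G(K)$. By restriction of scalars, we may therefore assume that $G$ is simply connected and absolutely almost simple.

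If $h\le8$, then $\rho(U)\ge2/h\ge1/4$. For $h\ge9$, we use the list of Tits indices over local fields [T, Table II]. Note that if $\lambda$ has integral weights in $[-2,2]$, and $j$ occurs $d_j$ times, then $r(\lambda)=d_1/(\dim G+d_2)$. Below, $N$ is the dimension of the standard representation over $\overline K$.

**Inner type $A$.** Here $G=\mathrm{SL}_m(D)$ with $m\ge2$ and $\deg D=d$. The grading by two nearly equal blocks gives
$$r(\lambda)=\frac{\lfloor m^2/4\rfloor d^2}{m^2d^2-1}>\frac29.$$
For $d=1$ this is at least $1/4$.

**Outer type $A$ ($N\ge9$) and type $C$ ($N\ge10$).** There is a $\lambda$ whose weights on the standard representation are $\pm1/2$, together with $e\le2$ zeros. The respective values of $r(\lambda)$ are
$$\frac{N^2-e^2}{4(N^2-1)}>\frac29,\qquad \frac{(N-e)(N+e+2)}{4N(N+1)}\ge\frac14.$$

**Types $B$ and $D$ ($N\ge11$).** The anisotropic part of the defining form has absolute dimension at most $6$. So for every even $i\le(N-6)/2$, there is a $\lambda$ whose nonzero weights on the standard representation are $\pm1$, each with multiplicity $i$. It has
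$$r(\lambda)=\frac{2i(N-2i)}{N(N-1)+i(i-1)}.\tag{2.3}$$
Write $N=4i+x$ with $i$ even and $-2\le x\le5$. Then $2\le i\le(N-6)/2$. The inequality $r(\lambda)>2/9$ is equivalent to $i^2+ix+5i+x-x^2>0$. This expression is concave in $x$ and positive at $x=-2$ and $x=5$.

**Types $F_4,E_6,E_7,E_8$.** In every index of these types over $K$, the vertex adjacent to the affine vertex is distinguished. We may therefore take $\lambda$ to be the coroot of the highest root. The values of $r(\lambda)$ are
$$14/53,\qquad20/79,\qquad32/134,\qquad56/249,$$
all greater than $2/9$. $\square$

### Proof of Corollary D

First, split groups satisfy $\rho(U)\ge6/25$. Only types $B,D,E_7,E_8$ need further checking.

- For types $B,D$ with $11\le N\le25$, write $N=4i+x$ with $-1\le x\le2$. In the split case, (2.3) is also available for odd $i$. The required inequality becomes $i(15+x-i)\ge3x(x-1)$, which holds since $3\le i\le6$.
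- For $N\ge26$, take weights $\pm1/2$, each with multiplicity $\lfloor N/2\rfloor$. This gives $(N-2)/(4N-4)$ for even $N$ and $(N-1)/(4N)$ for odd $N$.
- For $E_7$, the fundamental coweight with Levi type $A_6$ gives $35/(133+7)$. For $E_8$, the one with Levi type $D_7$ gives $64/(248+14)$.

We may assume that every finite-index subgroup of $\Gamma$ has finite abelianization, since otherwise $\rho(\Gamma)=\infty$. By the proof of [LL, Thm. 9.1], a finite-index subgroup of $\Gamma$ then maps onto a Zariski-dense subgroup $\Gamma_1$ of an absolutely simple adjoint group over a global field.

By Pink's strong approximation theorem [P], the field and the group can be chosen so that, at almost every place, the closure of $[\Gamma_1,\Gamma_1]$ is the image of a compact open subgroup of the simply connected cover. By Chebotarev's theorem, the group splits at one of these places. Since $[\Gamma_1,\Gamma_1]$ has finite index in $\Gamma_1$, we get $\rho(\Gamma)\ge6/25$. $\square$

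## 3. Reducing upper bounds to linear algebra

From now on $\operatorname{char}K=0$. Let $\mathfrak g$ be either $\operatorname{Lie}G$ or its direct sum with a one-dimensional centre.

Let $F$ be a complete discretely valued field with valuation ring $O\supset K$, uniformizer $t$ and residue field $k$. For a $K$-space $W$ and $x\in W\otimes F$, put
$$\deg x=\inf\{j:t^jx\in W\otimes O\}.$$
For $O$-lattices $A,B$ in the same space, put
$$[A:B]=\operatorname{length}(A/A\cap B)-\operatorname{length}(B/A\cap B).$$
Write $M=\mathfrak g\otimes O$.

A **test datum** over $F$ consists of a regular semisimple $X\in\mathfrak g\otimes F$ with integral central component, and an $O$-module $\mathcal D$ of $K$-derivations of $F$, such that
$$\deg\delta f\le\deg f\quad(\delta\in\mathcal D,\ f\in F),\qquad \mathcal T:=\{\delta X:\delta\in\mathcal D\}\supset M.\tag{3.1}$$
Then $\mathcal T\subset t^{-\deg X}M$ is a lattice. Define
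$$\nu=[\mathcal T:M],\qquad \ell=[M+[X,M]:M].$$
Thus $\ell$ is the largest degree of a minor of $\operatorname{ad}X$, counting the empty minor $1$.

We may replace $F$ by a finite extension. The derivations extend uniquely. They still satisfy (3.1), because in residue characteristic zero a finite extension is an unramified extension followed by adjoining a root of a uniformizer. Both $\nu$ and $\ell$ are multiplied by the ramification index.

**Proposition 3.1.** *There is a test datum with $\ell>0$ and*
$$\rho(U)\le 2(\nu-\ell)/\ell,$$
*such that every central division $K$-algebra remains a division algebra over $k$.*

*Proof.* Shrink $U$ to $\exp\mathfrak u$ for a small Lie lattice $\mathfrak u$. By the orbit method [H, J], its irreducible representations correspond to the orbits $\Omega$ on the Pontryagin dual of $\mathfrak u$, and have dimension $|\Omega|^{1/2}$. The size of the orbit of $\omega$ is the index of the radical of $\omega([\cdot,\cdot])$.

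Identify the dual with a quotient of $\operatorname{Lie}G$ by means of the Killing form. Then the representation zeta function converges at $s$ exactly when
$$\int_{\operatorname{Lie}G}J(X)^{-1-s/2}\,dX<\infty,$$
where $J(X)$ is the largest absolute value of a minor of $\operatorname{ad}X$.

By Hironaka's theorem, there is a smooth projective birational model over the projective closure of $\operatorname{Lie}G$ with the following properties:

- the minors generate an invertible fractional ideal, with pole divisor $\sum\ell_EE$;
- $\operatorname{div}(dX)=-\sum(\nu_E+1)E$;
- the divisors $E$ have simple normal crossings.

In local coordinates the integrand is monomial. So the integral converges exactly when $(1+s/2)\ell_E>\nu_E$ for every $E$ with a $K$-point. If $\ell_E=0$, then $X$ is regular along $E$, so $\nu_E<0$. Consequently
$$1+\rho(U)/2=\nu_E/\ell_E$$
for some $E$ with $\ell_E>0$ and with a smooth $K$-point.

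Let $X_0$ be the generic point of $\operatorname{Lie}G$. Let $t$ be a uniformizer along $E$, and let $z_2,\dots,z_{\dim G}$ lift a transcendence basis of $K(E)$. The derivations $t\partial_t,\partial_{z_2},\dots$ do not increase degrees. By the Jacobian formula, their values on $X_0$ span a lattice of relative length $\nu_E$ over the standard lattice.

Adjoin indeterminates $w_i$ with the Gauss valuation, and let $F$ be the completion. Put $X=X_0+\sum w_ie_i$, where $(e_i)$ is a basis of $\mathfrak g$. Let $\mathcal D$ be spanned by the previous derivations and the $\partial_{w_i}$. This is a test datum with $\nu\ge\nu_E$ and $\ell=\ell_E$.

Finally, the smooth $K$-point embeds $k=K(E)(w)$ in an iterated Laurent series field over $K$. Division algebras remain division algebras over such a field. $\square$

The next lemma is an infinitesimal version of Birkhoff's count of submodules. Let $D$ be a central division $K$-algebra of degree $d\ge1$ such that $D_k=D\otimes k$ is a division algebra. Then $O_D=D\otimes O$ is a possibly noncommutative discrete valuation ring with central uniformizer $t$, so the theory of elementary divisors applies. Put $L=O_D^n$ and $V=L\otimes_OF$, and take $M=\operatorname{End}L$. Endomorphisms are right $D$-linear.

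**Lemma 3.2.** *Let $\Lambda^-\subset L\subset\Lambda^+$ be $O_D$-lattices with $\Lambda^+/\Lambda^-\cong\bigoplus_iO_D/t^{p_i}$. Put $n_j=\#\{i:p_i\ge j\}$ and*
$$\mathcal S=M+\{\eta\in\operatorname{End}V:\eta L\subset\Lambda^+,\ \eta\Lambda^-\subset\Lambda^-\}.$$

1. *We have $[\mathcal S:M]\le d^2\sum_{j\ge1}\lfloor n_j^2/4\rfloor$.*
2. *If $\delta\in\mathcal D$, $\xi\in\operatorname{End}V$, and $\nabla=\delta-\xi$ preserves both $\Lambda^\pm$, then $\xi\in\mathcal S$.*

*Proof.* Put $Q=\Lambda^+/\Lambda^-$ and $Q'=L/\Lambda^-$, and define $n_j'$ for $Q'$ as $n_j$ was defined for $Q$. Then $\mathcal S/M$ embeds in $\operatorname{Hom}(Q',Q)/\operatorname{Hom}(Q',Q')$. This quotient has length $d^2\sum_jn_j'(n_j-n_j')$, which proves (1).

For (2), choose a basis $f_i$ of $L$ such that the $t^{m_i}f_i$ form a basis of $\Lambda^-$. Define $\eta\in\operatorname{End}V$ by $\eta f_i=\nabla f_i$. Then $\eta L\subset\Lambda^+$, and
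$$\eta(t^{m_i}f_i)=\nabla(t^{m_i}f_i)-\delta(t^{m_i})f_i\in\Lambda^-.$$
Also $(\eta+\xi)f_i=\delta f_i\in L$, so $\eta+\xi\in M$. $\square$

**Lemma 3.3.** *Take a test datum for $\mathfrak{gl}_n$ in which $X$ has eigenvalues $\lambda_i\in F$ and spectral projectors $P_i$. Then, for $i\ne j$,*
$$0\le\deg P_i\le\deg(\lambda_i-\lambda_j)\le\deg X.$$

*Proof.* Only the middle inequality needs proof. Let $Z$ be a matrix unit, and choose $\delta\in\mathcal D$ with $\delta X=Z$. Put $c_r=\delta\lambda_r=\operatorname{tr}(P_rZ)$. We have
$$\delta P_r=\sum_{s\ne r}\frac{P_rZP_s+P_sZP_r}{\lambda_r-\lambda_s}.$$
Since $Z$ is constant of rank one, it follows that
$$\delta c_r=2c_r\sum_{s\ne r}\frac{c_s}{\lambda_r-\lambda_s}.$$
By (3.1), $(c_r-c_s)/(\lambda_r-\lambda_s)\in O$, and $\delta c_r/c_r\in O$ when $c_r\neq0$. Hence
$$c_r\sigma_r\in O,\qquad\text{where }\sigma_r=\sum_{s\ne r}(\lambda_r-\lambda_s)^{-1}.$$

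Suppose that $\deg c_i>h:=\deg(\lambda_i-\lambda_j)$. Let $I=\{r:\deg(\lambda_r-\lambda_i)\le h\}$, which contains $i$ and $j$. For $r\in I$ we have $\deg(c_r-c_i)\le h$, so $\deg c_r>h$ and $\deg\sigma_r<-h$. Therefore
$$\sum_{r\in I}(\lambda_r-\lambda_i)\sigma_r\in tO.$$
In this sum, each pair $\{r,s\}\subset I$ contributes $1$, and the terms with $s\notin I$ lie in $tO$. So $\binom{|I|}2\in tO$, which is impossible. Thus every entry of $P_i$ has degree at most $h$. $\square$

## 4. Proof of Theorem C

Take a datum from Proposition 3.1. After finite extensions of $K$ and $F$, we may assume that $\mathfrak g$ is split and that $X=\operatorname{Ad}(g)H$. Here $H\in\mathfrak h\otimes F$ for a split Cartan subalgebra $\mathfrak h$.

Use the Killing form if $\mathfrak g$ is semisimple, and the trace form if $\mathfrak g=\mathfrak{gl}_n$. Let $\mathfrak t$ be the centralizer of $X$, and let $\operatorname{pr},\operatorname{pr}'$ be the projections onto $\mathfrak t,\mathfrak t^\perp$. Put
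$$\mathfrak t_O=\operatorname{Ad}(g)(\mathfrak h\otimes O),\quad \mathfrak t_M=\mathfrak t\cap M,\quad\kappa=[\mathfrak t_O:\mathfrak t_M],\quad M'=\operatorname{pr}'M,\quad h_\alpha=\deg\alpha(H).$$
Integrality of eigenvalues gives $\mathfrak t_M\subset\mathfrak t_O$. Both $M$ and $\mathfrak t_O$ are self-dual. So $\operatorname{pr}M$ is dual to $\mathfrak t_M$, and $[\operatorname{pr}M:\mathfrak t_O]=\kappa$.

For $\delta\in\mathcal D$ put $\xi_\delta=(\delta g)g^{-1}$, so that
$$\delta X=\operatorname{Ad}(g)\delta H+[\xi_\delta,X].$$
Let $\Xi=\{\operatorname{pr}'\xi_\delta:\delta\in\mathcal D\}$. Then $\operatorname{pr}'\mathcal T=[X,\Xi]$, and (3.1) gives
$$\deg\alpha(\operatorname{pr}W)\le h_\alpha\qquad(W\in\mathcal T).\tag{4.1}$$

Compute $\nu-\ell=[\mathcal T:M+[X,M]]$ on the image and the kernel of $\operatorname{pr}$. Since $[X,M]=[X,M']\subset\mathfrak t^\perp$, we get
$$\nu-\ell\le[\operatorname{pr}\mathcal T:\mathfrak t_O]-\kappa+[\Xi:M'].\tag{4.2}$$
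Also $M'/(M\cap\mathfrak t^\perp)\cong\operatorname{pr}M/\mathfrak t_M$, so
$$\ell\ge\big[[X,M']:M\cap\mathfrak t^\perp\big]=2\sum_{\alpha>0}h_\alpha+2\kappa.\tag{4.3}$$

### The bound 1

Take $\mathfrak g$ semisimple. Define $e_\alpha\ge0$ by $\alpha(\mathfrak t_M)=t^{e_\alpha}O$. Let $\tau_\alpha\in\mathfrak t$ represent $\alpha$ under the Killing form. By (4.1) and $M\subset\mathcal T$, we have $t^{h_\alpha}\tau_\alpha\in M$. Since $\alpha(\tau_\alpha)\in\mathbb Q^\times$, this shows that $e_\alpha\le h_\alpha$.

Using the simple roots as coordinates on $\mathfrak t_O$, we obtain
$$[\operatorname{pr}\mathcal T:\mathfrak t_O]-\kappa\le\sum_{\alpha\text{ simple}}(h_\alpha-e_\alpha)\le\sum_{\alpha>0}(h_\alpha-e_\alpha).\tag{4.4}$$

We bound $\Xi$ by adapting the Kazhdan–Lusztig dimension count for split affine Springer fibres [KL]. Write $g=g_0g_1$ by the Iwasawa decomposition, with $g_0\in G(O)$ and $g_1$ in the standard Borel subgroup. Differentiating gives $\Xi\subset\mathfrak n+M'$, where $\mathfrak n$ is the sum of the positive root spaces of $\mathfrak t$.

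Choose $\tau\in\mathfrak t_M$ with $\deg\alpha(\tau)=-e_\alpha$ for every $\alpha$. Then $[\xi_\delta,\tau]=\operatorname{pr}'(\delta\tau)\in M'$, and $[\tau,M']\subset M'$. So $(\Xi+M')/M'$ embeds in the kernel of $\operatorname{ad}\tau$ on $\mathfrak n/(\mathfrak n\cap M')$. That kernel has length $\sum_{\alpha>0}e_\alpha$.

Together with (4.2)–(4.4), this gives
$$\nu-\ell\le\sum_{\alpha>0}h_\alpha\le\ell/2.$$
Hence $\rho(U)\le1$.

### The bound 1/2

Take $\mathfrak g=\mathfrak{gl}_n$ with $n\geq4$. Put
$$p_i=\deg P_i,\qquad\Lambda^+=\bigoplus_iP_iL,\qquad\Lambda^-=\bigoplus_it^{p_i}P_iL.$$
Choose $g$ so that its columns generate $\Lambda^+$. Then $\delta-\xi_\delta=g\circ\delta\circ g^{-1}$ preserves $\Lambda^\pm$, so $\xi_\delta\in\mathcal S$ by Lemma 3.2. Since also $\mathfrak t_O\subset\mathcal S$,
$$[\Xi:M']\le[\mathcal S:M]-\kappa\le\tfrac14\sum_jn_j^2-\kappa.\tag{4.5}$$

Next we use the classical conductor inequality, which here reads
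$$2\kappa\ge\sum_ip_i=\sum_jn_j.\tag{4.6}$$
To prove it, choose $\omega\in\operatorname{pr}M$ whose $P_i$-coordinate has degree $p_i$ for every $i$. Multiplication by $\omega$ embeds $\mathfrak t_M/\bigoplus_it^{p_i}OP_i$ in $\operatorname{pr}M/\mathfrak t_O$. Thus $\sum p_i-\kappa\le\kappa$.

For $j\ge1$, call two eigenvalues equivalent if their difference has degree less than $j$. Let $c_j$ be the number of classes and $m_j$ the number of unordered inequivalent pairs. Then
$$\sum_{\alpha>0}h_\alpha=\sum_jm_j,\qquad m_j\ge(c_j-1)(n-c_j/2),\qquad n_j\le c_j.$$
The last inequality holds because, by Lemma 3.3, each $\lambda_i$ with $p_i\ge j$ forms a class by itself.

Choose a spanning tree on the eigenvalues in which every class, for every $j$, is connected. Use its edges and the trace as coordinates on $\mathfrak t_O$. Traces of elements of $\mathcal T$ are integral, so (4.1) gives
$$[\operatorname{pr}\mathcal T:\mathfrak t_O]\le\sum_j(c_j-1).$$
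Combining this with (4.2), (4.3), (4.5) and (4.6),
$$\nu-\ell-\frac\ell4\le\sum_{j\ge1}\Big(c_j-1+\frac{n_j^2-5n_j}4-\frac{m_j}2\Big).$$

Each summand is convex in $n_j\in[0,c_j]$. At $n_j=0$ it is nonpositive, because $n-c_j/2\ge2$. At $n_j=c_j$ it equals $\frac12\binom{c_j}2-1-\frac12m_j<0$. Hence $\nu-\ell\le\ell/4$, and $\rho(U)\le1/2$. $\square$

## 5. Proof of Theorem B

We need a lemma that adapts the standard proof of Laffey's theorem on commutators of rank one [L].

**Lemma 5.1.** *Let $D_k$ be a central division $k$-algebra of prime degree $d$. Let $W\ne0$ be a right $D_k$-space of dimension at most $3$. Let $A,B\in\operatorname{End}W$, $x\in W$ and $y\in\operatorname{Hom}(W,D_k)$ satisfy*
$$\sum_jA^jxD_k=W,\qquad\bigcap_j\ker(yA^j)=0,\qquad[A,B]=x\zeta y\ \text{ with }\zeta\in D_k^\times.$$
*Then the centralizer of $B$ has $k$-dimension at most $9d$.*

*Proof.* Suppose that a root $\lambda$ of the reduced characteristic polynomial of $B$ has degree prime to $d$. All hypotheses persist over $k(\lambda)$, where $B'=B-\lambda$ is singular.

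If $y$ kills $\ker B'$, then $\ker B'$ is $A$-stable, which contradicts the second hypothesis. Otherwise, apply the commutator identity to some $w\in\ker B'$ with $yw\ne0$. It gives $x\in\operatorname{im}B'$. Then $\operatorname{im}B'$ is $A$-stable, which contradicts the first hypothesis.

So every irreducible factor has degree divisible by $d$. The total degree is at most $3d$, so every root has multiplicity at most $3$. The dimension of the centralizer is at most the sum of the squared multiplicities, hence at most $9d$. $\square$

Take the datum of Proposition 3.1 for $\mathfrak g=M_3(D)$. Use the notation $L,V$ of Lemma 3.2, write $\operatorname{tr}$ for the reduced trace, and put $b=\deg X>0$.

The leading coefficient of $X$ is noncentral, so in some $D_k$-basis it has a nonzero $(1,2)$ entry. Its adjoint map is then injective on $D_kE_{22}$. Hence $\ell\ge d^2b$. It therefore suffices to prove
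$$\nu-\ell\le\ell/9+118\,db.\tag{5.1}$$

### Step 1. Clusters of eigenvalues

Replace $F$ by the fixed field of a Sylow $d$-subgroup of the Galois group of the reduced characteristic polynomial of $X$. This extension has degree prime to $d$, so $D_k$ is still a division algebra.

The polynomial is separable of degree $3d<d^2$. It has no root in $F$, since such a root would have multiplicity at least $d$. So it has three irreducible factors of degree $d$, and $X$ is conjugate to $\operatorname{diag}(H_1,H_2,H_3)$ with noncentral $H_i\in D\otimes F$.

Put $c_i=\operatorname{tr}(H_i)/d$ and $h_i=\deg(H_i-c_i)$. The reduction of $t^{h_i}(H_i-c_i)$ is noncentral, so its reduced characteristic polynomial is irreducible of degree $d$.

Put $i$ and $j$ in the same *cluster* if $h_i=h_j\ge\deg(c_i-c_j)$. This gives a decomposition $V=\bigoplus_\gamma V_\gamma$ with projectors $e_\gamma$. For a cluster $\gamma$, let $h_\gamma$ be the common value of its $h_i$, let $c_\gamma$ be the mean of its $c_i$, and put
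$$X_\gamma=t^{h_\gamma}(X-c_\gamma)e_\gamma.$$

For $\gamma\ne\gamma'$, every difference between an eigenvalue on $V_\gamma$ and one on $V_{\gamma'}$ has degree
$$h_{\gamma\gamma'}:=\max\big(h_\gamma,h_{\gamma'},\deg(c_\gamma-c_{\gamma'})\big)>\tfrac12(h_\gamma+h_{\gamma'}).\tag{5.2}$$
Put $h_{\gamma\gamma}=h_\gamma$. By Lemma 3.3, applied over a splitting field, all these numbers lie in $[0,b]$.

Let $\mathfrak a$ act on each block $\operatorname{Hom}(V_{\gamma'},V_\gamma)$ as $t^{h_{\gamma\gamma'}}\operatorname{ad}X$. Its eigenvalues are integral. A nonunit eigenvalue comes from an ordered pair of eigenvalues of some $X_\gamma|_{V_\gamma}$ with equal residues. There are at most $9d$ such pairs in total.

By Hensel's lemma, there is a decomposition compatible with the blocks,
$$\operatorname{End}V=\mathfrak m\oplus\mathfrak z,\qquad\dim\mathfrak z\le9d,$$
where $\mathfrak m$ carries exactly the unit eigenvalues. The two projections, and the inverse of $\mathfrak a$ on $\mathfrak m$, are polynomials in $\mathfrak a$ over $O$. Put $h=h_1+h_2+h_3$. By (5.2),
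$$\Delta:=\deg\det(\operatorname{ad}X|_{\mathfrak m})\ge3d^2h-9db.\tag{5.3}$$

### Step 2. A bound for $\nu$

Let $R$ be the $O$-algebra generated by all $e_\gamma$ and $X_\gamma$. Over a splitting field, its elements are integral combinations of the spectral projectors of $X$. So $t^bR\subset M$ by Lemma 3.3. Define
$$\Lambda^+=RL,\qquad\Lambda^-=\{v:Rv\subset L\}.$$
Then $t^b\Lambda^+\subset\Lambda^-\subset L\subset\Lambda^+$. Both $\Lambda^\pm$ are $R$-stable, so they decompose into clusters, and $\mathfrak a$ preserves $\operatorname{End}\Lambda^\pm$.

Let $p_i\in[0,b]$, for $i\in\gamma$, be the elementary divisor exponents of $\Lambda_\gamma^+/\Lambda_\gamma^-$. Put
$$p_\gamma=\max_{i\in\gamma}p_i,\qquad\mu=\max_\gamma(2p_\gamma-h_\gamma)\le2b.$$
Since $\lfloor n^2/4\rfloor\le2n/3$ for $0\le n\le3$, Lemma 3.2 gives
$$[\mathcal S:M]\le\tfrac23d^2(p_1+p_2+p_3)\le d^2(\mu+h/3).\tag{5.4}$$

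Consider those $\delta\in\mathcal D$ with $\delta X\in\mathfrak m$. Write $\delta X=[\xi,X]$ with $\xi\in\mathfrak m$. These $\xi$ form a lattice $\Xi_0\subset\mathfrak m$.

Such a $\delta$ kills the eigenvalues of $X$, and $\nabla=\delta-\xi$ commutes with $X$. Therefore $[\nabla,e_\gamma]=0$ and $[\nabla,X_\gamma]\in OX_\gamma$. It follows that $\nabla$ induces $O_D$-linear maps
$$\varphi^\pm:\Lambda^\pm\to V/\Lambda^\pm$$
that commute with $R$.

Each $\varphi^\pm$ is thus represented by a block-diagonal $\eta\in\operatorname{End}V$ with $\mathfrak a\eta\in\operatorname{End}\Lambda^\pm$. The $\mathfrak m$-component of $\eta$ then lies in $\operatorname{End}\Lambda^\pm$. So
$$\varphi^\pm\in\mathfrak z/(\mathfrak z\cap\operatorname{End}\Lambda^\pm).$$
Moreover $t^{2b}\varphi^\pm=0$. Indeed, $\delta\Lambda^\pm\subset t^{-b}\Lambda^\pm$. Also $\delta X\in t^{-b}M\subset t^{-2b}\operatorname{End}\Lambda^\pm$, which gives $\xi\in t^{-2b}\operatorname{End}\Lambda^\pm$ because all $h_{\gamma\gamma'}\ge0$.

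The map $\delta\mapsto(\varphi^+,\varphi^-)$ is $O$-linear, and its image has length at most $2\cdot9d\cdot2b=36db$. Let $\Xi\subset\Xi_0$ be the image of its kernel. Then $[\Xi_0:\Xi]\le36db$, and $\Xi\subset\mathcal S\cap\mathfrak m$ by Lemma 3.2.

Put $M_0=M\cap\mathfrak m$. Since $M\subset\mathcal T\subset t^{-b}M$,
$$\nu\le9db+[\mathcal T\cap\mathfrak m:M_0]=9db+\Delta+[\Xi_0:M_0].$$
Using (5.4) and $[\mathcal S\cap\mathfrak m:M_0]\le[\mathcal S:M]$, we get
$$\nu\le\Delta+d^2(\mu+h/3)+45db-[\mathcal S\cap\mathfrak m:\Xi].\tag{5.5}$$
On the other hand, with the inverse taken on $\mathfrak m$,
$$\ell\ge[M_0+[X,M_0]:M_0]=\Delta+[(\operatorname{ad}X)^{-1}M_0+M_0:M_0]\ge\Delta.\tag{5.6}$$

If $\mu\le0$, then (5.3), (5.5) and (5.6) prove (5.1). Assume from now on that $\mu>0$. We must cancel the term $d^2\mu$ in (5.5).

### Step 3. Either $\ell$ is larger or $\Xi$ is smaller

Fix a cluster $\gamma$ with $2p_\gamma-h_\gamma=\mu$. Then $p_\gamma>0$, and $p_\gamma$ is the least integer with $t^{p_\gamma}\Lambda^+_\gamma\subset L$. So there are a standard basis column $x$, a standard basis row $y$, and some $j_0\ge0$ with
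$$\deg(yX_\gamma^{j_0}e_\gamma x)=p_\gamma.\tag{5.7}$$

Let $\mathcal C=\{\zeta\in O_D:x\zeta y\in\mathfrak m\}$. This is a saturated $O$-submodule of $O_D$, of rank $r\ge d^2-9d$. For $\zeta\in\mathcal C$, define $Y(\zeta)\in\mathfrak m$ by
$$[X,Y(\zeta)]=x\zeta y.$$
For every cluster $\beta$ we have $e_\beta x\in\Lambda^+$ and $y\Lambda^+_\beta\subset t^{-p_\beta}O_D$. Hence the blocks of $Y(\zeta)$ satisfy
$$Y(\zeta)_{\alpha\beta}\in t^{h_{\alpha\beta}-p_\beta}\operatorname{End}\Lambda^+.\tag{5.8}$$
By (5.2), $\Phi(\zeta):=yY(\zeta)x$ has degree at most $\max_{\alpha,\beta}(p_\alpha+p_\beta-h_{\alpha\beta})=\mu$.

Choose a basis $\zeta_1,\dots,\zeta_r$ of $\mathcal C$ adapted to the Smith normal form of $t^\mu\Phi:\mathcal C\to O_D$. Put
$$Y_j=Y(\zeta_j),\qquad m_j=\max(0,\deg\Phi(\zeta_j))\in[0,\mu],$$
and order the basis so that $m_1$ is smallest. The map $Y\mapsto yYx$ sends $M_0$ into $O_D$, and the image of $(\operatorname{ad}X)^{-1}M_0$ contains $\Phi(\mathcal C)$. So (5.6) gives
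$$\ell\ge\Delta+\sum_jm_j.\tag{5.9}$$

Put $\omega_j=\operatorname{tr}(X[Y_1,Y_j])=\operatorname{tr}(\zeta_1\Phi(\zeta_j))$. The vectors $x,y$ are constant. Differentiating the equations that define $Y_1$ and $Y_j$ therefore gives, for $\delta\in\mathcal D$,
$$\operatorname{tr}\big(\delta X\,[Y_1,Y_j]\big)=-\delta\omega_j-\operatorname{tr}\big(\Phi(\zeta_1)\,\delta\zeta_j\big)+\operatorname{tr}\big(\Phi(\zeta_j)\,\delta\zeta_1\big).$$
The right side has degree at most $m_j$. Thus the linear forms
$$f_j(\xi)=t^\mu\operatorname{tr}\big([\xi,X][Y_1,Y_j]\big)$$
satisfy
$$f_j(\Xi)\subset t^{\mu-m_j}O.\tag{5.10}$$

**Claim.** *There is $J\subset\{1,\dots,r\}$ with $|J|\ge r-27d$ such that the image of $\mathcal S\cap\mathfrak m$ under $(f_j)_{j\in J}$ contains $O^J$.*

Granting the claim, (5.10) gives
$$[\mathcal S\cap\mathfrak m:\Xi]\ge\sum_{j\in J}(\mu-m_j)\ge(d^2-36d)\mu-\sum_{j=1}^rm_j.$$
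Combine this with (5.5), (5.9) and $\mu\le2b$, and then use (5.3):
$$\nu-\ell\le d^2h/3+117db\le\Delta/9+118db\le\ell/9+118db.$$
This is (5.1).

### Step 4. Proof of the claim

We may assume $r>27d$. Choose a basis $(v_i)_{i\in\gamma}$ of $\Lambda^+_\gamma$ such that the $t^{p_i}v_i$ form a basis of $\Lambda^-_\gamma$. Let $\mathcal K$ consist of the endomorphisms of $\Lambda_\gamma^+$ that kill every $v_i$ with $p_i<p_\gamma$, extended by zero on the other clusters. They preserve $\Lambda^-$, so $\mathcal K\subset\mathcal S$.

On $\overline V=\Lambda^+_\gamma/t\Lambda_\gamma^+$, let $A$, $\bar x$, $\bar y$ and $B(\zeta)$ be the respective reductions of
$$X_\gamma,\qquad e_\gamma x,\qquad t^{p_\gamma}y|_{V_\gamma},\qquad t^{p_\gamma-h_\gamma}Y(\zeta)_{\gamma\gamma}.$$
Here $\zeta$ may be regarded as an element of $\mathcal C/t\mathcal C\subset D_k$. We have $[A,B(\zeta)]=\bar x\zeta\bar y$. By Step 1, $B(\zeta)$ is a polynomial in $\operatorname{ad}A$ applied to $\bar x\zeta\bar y$.

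Let $\xi\in\mathcal K$. By (5.8), the terms of $f_j(\xi)$ that involve another cluster $\beta$ have valuation at least
$$\mu-h_\gamma+2h_{\gamma\beta}-p_\gamma-p_\beta.$$
This is positive by (5.2). Hence $f_j(\xi)\in O$, with reduction
$$\operatorname{tr}\big(\bar\xi\,\Theta(\zeta_j)\big),\qquad\text{where }\Theta(\zeta)=[A,[B(\zeta_1),B(\zeta)]].$$

We bound the dimension of the space $\mathcal N$ of those $\zeta\in\mathcal C/t\mathcal C$ with $\operatorname{tr}(\bar\xi\,\Theta(\zeta))=0$ for all $\xi\in\mathcal K$. Put
$$V_1=\sum_jA^j\bar xD_k,\qquad V_0=\bigcap_j\ker(\bar yA^j),\qquad W=V_1/(V_1\cap V_0).$$
By (5.7), $W\ne0$. Every $B(\zeta)$ has image in $V_1$ and kills $V_0$, so it acts on $W$. Since $\zeta_1$ has nonzero reduction, Lemma 5.1 applies on $W$ to $A$ and $B(\zeta_1)$.

For $\zeta\in\mathcal N$, the image of $\Theta(\zeta)$ lies in the span of the $\bar v_i$ with $p_i<p_\gamma$. These vectors lie in $V_0$, because $yR\,t^{p_i}v_i\subset O_D$. Thus $\Theta(\zeta)$ acts as zero on $W$.

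On $W$, the map $\zeta\mapsto\Theta(\zeta)$ is the composite of three maps.

1. The map $\zeta\mapsto B(\zeta)$ is injective, since $[A,B(\zeta)]=\bar x\zeta\bar y$ and $\bar x,\bar y$ are nonzero on $W$.
2. The map $\operatorname{ad}B(\zeta_1)$ has kernel of dimension at most $9d$, by Lemma 5.1.
3. The map $\operatorname{ad}A$ has kernel of dimension at most $9d$, since the eigenvalues of $A$ have multiplicity at most $3$.

Hence $\dim\mathcal N\le18d$. So the reductions of the $f_j$ have rank at least $r-18d$ on $\mathcal K$. The submodule $\mathcal K\cap\mathfrak m$ is saturated in $\mathcal K$ and has corank at most $9d$, so their rank on it is at least $r-27d$. Nakayama's lemma now gives the claim, and Theorem B follows. $\square$
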